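\documentclass[11pt]{article}
\title{Localization length of weakly coupled Anderson chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ev}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}

\begin{document}
\maketitle

\begin{abstract}
We consider independent Anderson chains joined by a transverse hopping $\eps$, forming either a strip or the lattice $\Z^d$. We prove that as $\eps\to0$ the inverse localization length along the chains is $\gamma-(\kappa+o(1))\sigma^2/\log(1/\eps)$. Here $\gamma$ is the Lyapunov exponent of one chain, $\sigma^2$ is the variance in the corresponding central limit theorem, and $\kappa>0$ is a Brownian last passage constant, equal to $1/2$ for two chains. This establishes the logarithmic singularity predicted by Zillmer, Ahlers and Pikovsky in 2002, with the exact constant, at every energy and for every bounded, compactly supported single site density. The proof couples the logarithm of the Green function to Brownian last passage percolation. It also gives Tracy--Widom fluctuations for the planar model in a joint limit of weak coupling and large distance.
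\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\Gamma$ be either the lattice $\Z^{d-1}$ with $d\ge2$, or a finite connected graph with at least two vertices. The Anderson model on $\Z\times\Gamma$ with transverse hopping $\eps\in(0,1)$ is the operator
\begin{align}\label{eq:H}
H\psi(x,i)=-\psi(x+1,i)-\psi(x-1,i)-\eps\sum_{j\sim i}\psi(x,j)+V_{(x,i)}\psi(x,i).
\end{align}
We assume throughout that the $V_u$, $u\in\Z\times\Gamma$, are i.i.d.\ with a bounded, compactly supported density. We fix an energy $E\in\R$ and a vertex $o\in\Gamma$.

Write $|i-j|$ for the graph distance in $\Gamma$, and set $\dist((x,i),(y,j))=\max(|x-y|,|i-j|)$. Let $Q_R(u)$ be the closed ball of radius $R$ around $u$, and let $Q_R=Q_R((0,o))$. For a finite set $\Lambda$, let $H_\Lambda$ be the restriction of $H$ to $\Lambda$. The matrix $G_\Lambda=(H_\Lambda-E)^{-1}$ exists almost surely. The Green function of $H$ is $G=\lim_{R\to\infty}G_{Q_R}$, whenever this entrywise limit exists. The localization length is the reciprocal of the exponential rate at which $G$ decays along the chains.

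For $\eps=0$ the chains decouple, and the rate is given by the theory of Furstenberg and Le Page. Let $T_x=\left(\begin{smallmatrix}V_{(x,o)}-E&-1\\1&0\end{smallmatrix}\right)$ be the transfer matrices of one chain.

\begin{thmx}[One chain, see \cite{BL}]\label{thm:one}
There are $\gamma>0$ and $\sigma>0$ such that for every non-zero $e\in\R^2$,
\[
n^{-1/2}\big(\log\|T_n\cdots T_1e\|-\gamma n\big)\Rightarrow N(0,\sigma^2)\qquad\text{as }n\to\infty.
\]
\end{thmx}

Zillmer, Ahlers and Pikovsky \cite{ZAP} predicted that the localization length is singular at $\eps=0$: a weak coupling should change it by an amount of order $1/\log(1/\eps)$. Their evidence consists of simulations and a Fokker--Planck treatment of a model with white noise potentials. The effect is a counterpart of the coupling sensitivity of chaos found by Daido \cite{Daido}, see also \cite{ZAP0}. We prove this prediction and identify the constant.

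The constant comes from a last passage problem. For real $x\le y$, a \emph{path} $\pi$ from $(x,i)$ to $(y,j)$ consists of a nearest neighbor walk $i=j_0,\dots,j_r=j$ in $\Gamma$ and times $x=x_0\le x_1\le\dots\le x_{r+1}=y$. Its number of jumps is $|\pi|=r$. For a family of functions $f=(f_j)_{j\in\Gamma}$ we write
\[
f(\pi)=\sum_{l=0}^{r}\big(f_{j_l}(x_{l+1})-f_{j_l}(x_l)\big).
\]
Let $B=(B_j)_{j\in\Gamma}$ be independent standard Brownian motions, and define
\begin{align}\label{eq:kappa}
D(u,v)=\sup_{\pi:u\to v}\big(B(\pi)-|\pi|\big),\qquad \kappa_\Gamma=\lim_{T\to\infty}\frac1T\,\ev D((0,o),(T,o)).
\end{align}
The limit exists, depends only on $\Gamma$, and lies in $[\frac12,\infty)$, see Lemma \ref{lem:BLPP}. From now on
\[
L=\log(1/\eps).
\]

\begin{theorem}[Logarithmic law]\label{thm:main}
For all sufficiently small $\eps$ the Green function $G$ exists almost surely, and the limit
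\[
\gamma_\Gamma(\eps)=-\lim_{n\to\infty}\frac1n\log|G((0,o),(n,o))|
\]
exists in mean and is non-random. As $\eps\to0$,
\begin{align}\label{eq:main}
\gamma_\Gamma(\eps)=\gamma-\frac{\kappa_\Gamma\,\sigma^2}{L}+O\big(L^{-1-1/50}\big).
\end{align}
If $\Gamma$ is finite, then $\gamma_\Gamma(\eps)$ is the smallest positive Lyapunov exponent of the transfer matrices of $H$. For two chains $\kappa_\Gamma=\frac12$, and the two positive exponents are $\gamma\pm\frac{\sigma^2}{2L}+O(L^{-1-1/50})$.
\end{theorem}

In particular, weak coupling always increases the localization length. To leading order the potential enters only through $\gamma$ and $\sigma^2$.

To our knowledge, even the order of the correction in \eqref{eq:main} had not been proved for any $\Gamma$. For finite $\Gamma$ the convergence $\gamma_\Gamma(\eps)\to\gamma$ follows from the continuity theorem of Avila, Eskin and Viana \cite{AEV}. The expansion of Schulz-Baldes \cite{SB} concerns the opposite regime of weak disorder at fixed coupling. Weakly coupled chains in $\Z^3$ have been studied numerically, see e.g.\ \cite{MRSU}.

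Sharp inverse logarithmic laws are known in two related settings. One is certain products of almost diagonal $2\times2$ matrices \cite{DSS,CGGH}. The other is the parabolic Anderson model with a potential that is white in time, where a Brownian last passage constant governs the limit of small diffusivity \cite{CKM,CMS}. The first setting has a one-dimensional projective dynamics, and the second has positive path weights. The model \eqref{eq:H} has neither.

\subsection{Outline of the proof}

The Green function of one chain is the inverse of a tridiagonal matrix, so it can be expressed through ratios of a single solution of the eigenvalue equation. Its logarithm between $x$ and $y$ is close to $-\gamma|y-x|$ plus a martingale increment, which we embed in a Brownian motion. Ratio formulas and Brownian embeddings of this kind are also used by Li, Valk\'o and Xu \cite{LVX} for the tridiagonal Laguerre model. Expanding $G$ in powers of $\eps$ gives a sum over paths in which each jump costs $L$. The Brownian gain balances this cost when the jumps are about $L^2$ apart, and this produces a gain of order $1/L$ per unit length. Two difficulties have to be overcome.

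\subsubsection*{Cancellations}
The terms of the expansion have signs, so the largest term need not bound the sum from below. We show that $|G(u,v)|$ is at least $|G(u,w)G(w,v)|$, up to a factor whose logarithm has exponential tails. The proof averages over the single variable $V_w$, as in the decoupling arguments of \cite{AM}. The inequality lets us cut an optimal path into pieces that are too short for cancellations to matter. For energies below the spectrum such an inequality follows from positivity, and it is the basis of Zerner's work \cite{Zerner}.

\subsubsection*{Resonances}
In Theorem \ref{thm:main} the distance tends to infinity before $\eps\to0$, and the expansion need not converge in large volumes. We pass to infinite volume with the finite volume method of \cite{ASFH}, applied to $\ev|G|^s$. To retain the exact constant we take $s\ll1/L$ and boxes much longer than $L^2$. In such boxes resonances are too likely to be discarded directly. We control them by a first application of the method on the scale $L^{3/2}$.

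\subsection{Fluctuations of the Green function}

For $b>0$ set $D_b(u,v)=\sup_{\pi:u\to v}(\sigma B(\pi)-b|\pi|)$. By Brownian scaling,
\begin{align}\label{eq:scaling}
D_b((x,i),(y,j))\stackrel{d}{=}b\,D\big((\sigma^2x/b^2,i),(\sigma^2y/b^2,j)\big).
\end{align}

\begin{theorem}[Last passage approximation]\label{thm:coupling}
There is $c>0$ such that the following holds for all small $\eps$ and all integers $1\le n\le L^3$. One can couple $V$ and $B$ so that, with probability at least $1-e^{-c\log^2L}$,
\[
\big|\log|G(u,v)|+\gamma(y-x)-D_L(u,v)\big|\le n^{1/4}\Big(1+|i-j|+\frac n{L^2}\Big)\log^5L
\]
for all sites $u=(x,i)$, $v=(y,j)$ with $0\le x\le y\le n$ and $|i-o|,|j-o|\le L^3$.
\end{theorem}

The description of an Anderson insulator by directed paths goes back to Nguyen, Spivak and Shklovskii \cite{NSS}. Somoza, Ortu\~no and Prior \cite{SOP} found numerically that the logarithm of the conductance in the plane has Tracy--Widom fluctuations. Theorem \ref{thm:coupling} gives a version of this for the Green function. Let $\lambda_k$ be the largest eigenvalue of a $k\times k$ Hermitian matrix $M$ with density proportional to $e^{-\operatorname{tr}M^2/2}$.

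\begin{theorem}\label{thm:TW}
Let $\Gamma=\Z$ and $\eps\to0$. Suppose that the integers $n=n_\eps$, $k=k_\eps$ satisfy $n\le L^2/\log^3L$ and $1\le k\le n^{3/14}/\log^5L$. Set
\[
Y_\eps=\frac{\log|G((0,1),(n,k))|+\gamma n+(k-1)L}{\sigma\sqrt n}.
\]
If $k$ is fixed, then $Y_\eps\Rightarrow\lambda_k$. If $k\to\infty$, then $k^{1/6}(Y_\eps-2\sqrt k)$ converges in law to the GUE Tracy--Widom distribution.
\end{theorem}

The passage from a Brownian approximation to the Tracy--Widom law follows the work on thin rectangles in \cite{BS,BM}. The exponent $3/14$ is the one that Skorokhod embedding gives in \cite{BS}. We make no claim about the fluctuations at fixed $\eps$.

\subsection*{Outline of the rest of the paper}

Section \ref{sec:prelim} collects the tools, and Section \ref{sec:paths} compares finite volume Green functions with optimal paths. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and Theorems \ref{thm:coupling} and \ref{thm:TW} in Section \ref{sec:fluct}. Two lemmas about Brownian motion are proved in the Appendix.

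\section{Preliminaries}\label{sec:prelim}

The letters $C,c$ denote positive constants that depend only on $\Gamma$, $E$ and the law of the potential. They may change from line to line, while numbered constants are fixed. Since $\Gamma$ is finite or transitive, the constants do not depend on $o$. We write $\kappa=\kappa_\Gamma$ and always assume that $L$ is large enough.

\subsection{Green functions in finite volume}

For neighboring sites $u\sim v$ let $h_{uv}\in\{1,\eps\}$ be the hopping between them. We use the a priori bound of Aizenman and Molchanov \cite{AM}, see also Chapter 8 of \cite{AW}.

\begin{fact}\label{fact:AM}
For every finite $\Lambda$, all $u,v\in\Lambda$ and all $0<s\le\frac12$,
\[
\ev\big[\,|G_\Lambda(u,v)|^s\,\big|\,V_w,\ w\notin\{u,v\}\big]\le C.
\]
\end{fact}

The uniformity in $s$ follows from the case $s=\frac12$ by Jensen's inequality. For non-negative random variables we write $X\preceq Y$ if $\pr(X>e^tY)\le Ce^{-ct}$ for all $t\ge0$. This relation may be chained or multiplied a bounded number of times, and it passes to almost sure limits.

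\begin{lemma}[Approximate triangle inequality]\label{lem:triangle}
The following hold uniformly in $\eps$, in the finite set $\Lambda$, and in $u,v,w\in\Lambda$.
\begin{enumerate}[(a)]
\item $|G_\Lambda(u,v)|\preceq1$ and $1\preceq|G_\Lambda(w,w)|$.
\item $|G_\Lambda(u,w)G_\Lambda(w,v)|\preceq|G_\Lambda(u,v)|$.
\item If $u\sim v$, then $h_{uv}\preceq|G_\Lambda(u,v)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim of (a) follows from Fact \ref{fact:AM}. Let $G'=G_{\Lambda\setminus\{w\}}$. The Schur complement formula gives
\[
q:=G_\Lambda(w,w)^{-1}=V_w-E-\sum_{z,z'\sim w}h_{wz}G'(z,z')h_{z'w}.
\]
Hence $|q|\preceq1$, which is the second claim. Note that $q-V_w$ does not depend on $V_w$.

If $w\in\{u,v\}$, then (b) follows from (a). Otherwise there are $\alpha,\beta$ not depending on $V_w$ with
\begin{align}\label{eq:schur}
G_\Lambda(u,w)=\frac\alpha q,\qquad G_\Lambda(w,v)=\frac\beta q,\qquad G_\Lambda(u,v)=G'(u,v)+\frac{\alpha\beta}q.
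\end{align}
There is nothing to prove on the event $\alpha\beta=0$. Off this event set $\mu=G'(u,v)/(\alpha\beta)$, so that
\[
G_\Lambda(u,v)=G_\Lambda(u,w)G_\Lambda(w,v)\cdot q\,(1+\mu q).
\]
Let $K\ge2$. If $|q|\le K$ and $|1+\mu q|\le K^{-2}$, then $|\mu|\ge1/(2K)$. Given the other potentials, this event therefore confines $V_w$ to an interval of length at most $4/K$. It follows that
\[
\pr(|1+\mu q|\le K^{-2})\le C/K+\pr(|q|>K).
\]
Thus $1\preceq|1+\mu q|$. Since $1\preceq|q|$ by (a), we obtain (b).

For (c), let $w\notin\{u,v\}$. If $G'(u,v)\ne0$, then \eqref{eq:schur} gives $G_\Lambda(u,v)=G'(u,v)(V_w-\zeta)/q$ with $\zeta$ not depending on $V_w$. Hence $|G'(u,v)|\preceq|G_\Lambda(u,v)|$. Use this to remove, one at a time, the boundedly many other neighbors of $u$ and $v$. Then $\{u,v\}$ is a connected component of the remaining set. There the Green function between $u$ and $v$ has absolute value $h_{uv}/|(V_u-E)(V_v-E)-h_{uv}^2|\ge ch_{uv}$.
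\end{proof}

For $0<s\le\frac12$ define
\begin{align*}
\tau_s(N)&=\sup\{\ev|G_\Lambda(u,v)|^s:\ \Lambda\text{ finite},\ u,v\in\Lambda,\ \dist(u,v)\ge N\},\\
m_s(n)&=\sup\{\ev|G_\Lambda(u,w)|^s:\ \Lambda\subset Q_n(u),\ u,w\in\Lambda,\ \dist(u,w)=n\}.
\end{align*}
The next lemma is a form of the finite volume criterion of \cite{ASFH}. We include the proof because we need constants that do not depend on $s$.

\begin{lemma}\label{lem:iterate}
For $0<s\le\frac12$, $n\ge1$ and $N\ge0$ we have $\tau_s(N)\le C\big(Cn^Cm_s(n)\big)^{\lfloor N/(n+2)\rfloor}$.
\end{lemma}

\begin{proof}
Let $\dist(u,v)\ge N\ge n+2$, and set $\Lambda_1=\Lambda\cap Q_n(u)$, $\Lambda_2=\Lambda\setminus Q_{n+1}(u)$. Two applications of the resolvent identity give
\[
G_\Lambda(u,v)=\sum_{w\sim w'}\ \sum_{z'\sim z}G_{\Lambda_1}(u,w)\,h_{ww'}\,G_\Lambda(w',z')\,h_{z'z}\,G_{\Lambda_2}(z,v),
\]
where $w,w',z',z\in\Lambda$ are at distances $n,n+1,n+1,n+2$ from $u$. There are at most $Cn^C$ terms. In each of them the two outer factors are independent of each other and of $V_{w'},V_{z'}$. The subadditivity of $x\mapsto x^s$ and Fact \ref{fact:AM} give $\tau_s(N)\le Cn^Cm_s(n)\tau_s(N-n-2)$. Iterate, and use $\tau_s(0)\le C$.
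\end{proof}

\subsection{A single chain}

Fix $R\ge3$. For $j\in\Gamma$ let $\phi_j$ solve
\[
\phi_j(x+1)=(V_{(x,j)}-E)\phi_j(x)-\phi_j(x-1),\qquad\phi_j(-R-1)=0,\quad\phi_j(-R)=1,
\]
and set
\[
\Phi_j(x)=(\phi_j(x),\phi_j(x-1))^\top,\qquad S_j(x)=\gamma x-\log\|\Phi_j(x)\|,\qquad-R\le x\le R.
\]

\begin{lemma}\label{lem:embed}
There is a constant $C_0$ such that the following hold for every $R$ and $j$.
\begin{enumerate}[(a)]
\item For $x,y\in[-R,R]\cap\Z$ and $t\ge1$ we have $\pr\big(|S_j(y)-S_j(x)|>C_0\sqrt{t|y-x|}\big)\le2e^{-t}$.
\item Let $1\le n\le R$. The potential on the chain $j$ can be coupled to a standard Brownian motion $B_j$ so that for all $t\ge1$,
\[
\pr\Big(\sup_{0\le x\le n}|S_j(\lfloor x\rfloor)-S_j(0)-\sigma B_j(x)|>C_0\big(n^{1/4}t^{3/4}+t\big)\Big)\le Cne^{-t}.
\]
\end{enumerate}
\end{lemma}

The proof is in the Appendix. We always carry out the coupling independently on different chains.

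\subsection{Brownian last passage percolation}

Let $a(T)=\ev D((0,o),(T,o))$. The following lemma is also proved in the Appendix.

\begin{lemma}\label{lem:BLPP}
The suprema defining $D$ and $D_b$ are almost surely attained, and the following hold.
\begin{enumerate}[(a)]
\item Let $i\in\Gamma$, $T>0$ and $t\ge1$. With probability at least $1-4e^{-t}$, every path $\pi$ that starts at $(0,i)$ and ends at time $T$ satisfies $|B(\pi)|\le C\sqrt{tT(|\pi|+1)}$.
\item The limit $\kappa$ in \eqref{eq:kappa} exists, is finite, and does not depend on $o$. For all $i,j\in\Gamma$ and $T,\theta>0$,
\[
\ev e^{\theta D((0,i),(T,j))}\le e^{\theta\kappa T+\theta^2T/2}.
\]
\item For $T\ge2$ we have $\kappa T-C\sqrt T\log T\le a(T)\le\kappa T$.
\item If $\Gamma$ is a single edge, then $\kappa=\frac12$. In general $\kappa\ge\frac12$.
\end{enumerate}
\end{lemma}

\section{Comparison with optimal paths}\label{sec:paths}

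In this section the parameters $R\ge3$ and $t$ satisfy
\begin{align}\label{eq:range}
\log R\le t\le c_0L,
\end{align}
where $c_0$ is a sufficiently small constant. A \emph{lattice path} is a path with integer times that only uses chains meeting $Q_R$.

\subsection{A good event}

For an integer interval $J$ let $g_{j,J}=G_{J\times\{j\}}$. Let $\cA=\cA(R,t)$ be the event that the following hold for all chains $j$ meeting $Q_R$.
\begin{enumerate}
\item[(A1)] $e^{-t}\le|g_{j,J}(x,x)|\le e^t$ for all intervals $J\subset[-R,R]$ and all $x\in J$.
\item[(A2)] $|S_j(y)-S_j(x)|\le C_0\sqrt{t|y-x|}$ for all $x,y\in[-R,R]\cap\Z$.
\item[(A3)] $|G_{Q_R}(u,v)|\ge e^{-t}|G_{Q_R}(u,w)G_{Q_R}(w,v)|$ for all $u,v,w\in Q_R$, and $|G_{Q_R}(u,v)|\ge e^{-t}h_{uv}$ whenever $u\sim v$.
\end{enumerate}
On $\cA$, the Cauchy--Schwarz inequality shows that a lattice path of horizontal length $h$ satisfies
\begin{align}\label{eq:Spi}
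|S(\pi)|\le C_0\sqrt{th(|\pi|+1)}.
\end{align}

Given $1\le n\le R$, set
\begin{align}\label{eq:eta}
\eta=n^{1/4}t^{3/4}+t.
\end{align}
Let $\cC=\cC(R,n,t)$ be the event that the supremum in Lemma \ref{lem:embed}(b) is at most $C_0\eta$ for all chains meeting $Q_R$. Suppose that $\pi$ uses only these chains and has times in $[0,n]$, and let $\lfloor\pi\rfloor$ be obtained by rounding its times down. On $\cC$ we have
\begin{align}\label{eq:round}
|S(\lfloor\pi\rfloor)-\sigma B(\pi)|\le2C_0\eta(|\pi|+1).
\end{align}
Lemmas \ref{lem:triangle} and \ref{lem:embed} and a union bound give
\begin{align}\label{eq:goodprob}
\pr(\cA^c)+\pr(\cC^c)\le CR^Ce^{-ct}.
\end{align}

\begin{lemma}\label{lem:1d}
On $\cA$, for every chain $j$ meeting $Q_R$, every interval $J\subset[-R,R]$ and all $x\le y$ in $J$,
\[
\big|\log|g_{j,J}(x,y)|+\gamma(y-x)-S_j(y)+S_j(x)\big|\le Ct.
\]
\end{lemma}

\begin{proof}
We drop the index $j$. The case $x=y$ is (A1), so let $x<y$. The resolvent identity gives
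\[
g_J(x,y)=g_J(x,x)\;g_{[x+1,y-1]}(x+1,y-1)\;g_{J\cap(x,\infty)}(y,y),
\]
where the middle factor is $1$ if $y=x+1$. The middle factor does not depend on $J$, and the other two are controlled by (A1). It therefore suffices to treat $J=[-R,R]$. In this case $g_J(x,y)=g_J(y,y)\phi(x)/\phi(y)$. For $z>-R$, Cramer's rule gives $\phi(z-1)/\phi(z)=g_{[-R,z-1]}(z-1,z-1)$. By (A1) we get $|\phi(z)|\le\|\Phi(z)\|\le2e^t|\phi(z)|$ for all $z\in[-R,R]$. The claim follows from the definition of $S$.
\end{proof}

\subsection{Upper and lower bounds}

\begin{proposition}\label{prop:upper}
On $\cA$ the following holds for all $\Lambda\subset Q_R$ and all $u=(x,i)$, $v=(y,j)$ in $\Lambda$ with $h=y-x\ge0$:
\begin{align}\label{eq:up1}
\log|G_\Lambda(u,v)|\le-\gamma h+\max_{\pi}\big(S(\pi)-(L-Ct)|\pi|\big)+Ct,
\end{align}
where the maximum is over lattice paths from $u$ to $v$. Moreover,
\begin{align}
\log|G_\Lambda(u,v)|&\le-\gamma h-\tfrac14L|i-j|+C\big(t+\sqrt{th}+th/L\big)\label{eq:up2}\\
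&\le-\tfrac12\gamma h-\tfrac14L|i-j|+Ct.\label{eq:up3}
\end{align}
\end{proposition}

\begin{proof}
For $z\le z'$ put $\omega_k[z,z']=-\gamma(z'-z)+S_k(z')-S_k(z)$. This is an additive function of the interval. By (A2),
\begin{align}\label{eq:omega}
\omega_k[z,z']\le\sup_{\ell\ge0}\big(C_0\sqrt{t\ell}-\gamma\ell\big)\le Ct.
\end{align}
Let $g$ be the Green function of $\Lambda$ at $\eps=0$. It is a direct sum of matrices $g_{k,J}$. Let $A$ be the transverse adjacency matrix of $\Lambda$. Lemma \ref{lem:1d}, \eqref{eq:omega} and \eqref{eq:range} give $\|\eps gA\|\le e^{Ct-L}\le\frac12$. Hence
\[
G_\Lambda=\sum_{r\ge0}G^{(r)},\qquad G^{(r)}=\eps^r(gA)^rg.
\]
The entry $G^{(r)}(u,v)$ is a sum of at most $(CR)^r\le e^{Ctr}$ terms. They are indexed by walks $i=j_0,\dots,j_r=j$ and by integer sequences $x=x_0,x_1,\dots,x_{r+1}=y$, which need not be monotone. Let $I_l$ be the interval with endpoints $x_l$ and $x_{l+1}$. By Lemma \ref{lem:1d}, a term has absolute value at most
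\[
\exp\Big(-rL+Ct(r+1)+\sum_{l=0}^r\omega_{j_l}(I_l)\Big).
\]
Set $\hat x_l=\min(y,\max_{m\le l}x_m)$. These times and the walk $(j_l)$ form a lattice path $\pi$ from $u$ to $v$. The interval $[\hat x_l,\hat x_{l+1}]$ is either a point or a subinterval of $I_l$. Applying \eqref{eq:omega} to the at most two remaining parts of $I_l$ gives $\omega_{j_l}(I_l)\le\omega_{j_l}[\hat x_l,\hat x_{l+1}]+Ct$. Therefore
\begin{align}\label{eq:term}
|G^{(r)}(u,v)|\le\exp\Big(-\gamma h-rL+Ct(r+1)+\max_{|\pi|=r}S(\pi)\Big).
\end{align}
Since $\sum_r|G^{(r)}(u,v)|\le2\sup_r2^r|G^{(r)}(u,v)|$, this proves \eqref{eq:up1}.

By \eqref{eq:Spi} we have $S(\pi)\le C_0\sqrt{th}+\frac14L|\pi|+Cth/L$. Together with $L-Ct\ge L/2$ and $|\pi|\ge|i-j|$, this gives \eqref{eq:up2}. Finally $C\sqrt{th}\le\gamma h/4+C^2t/\gamma$, and $Cth/L\le\gamma h/4$ if $c_0$ is small. This gives \eqref{eq:up3}.
\end{proof}

As $G_\Lambda$ is symmetric, \eqref{eq:up2} and \eqref{eq:up3} hold for all $u,v\in\Lambda$ with $h=|y-x|$.

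\begin{proposition}\label{prop:lower}
On $\cA$, for all $u=(x,i)$, $v=(y,j)$ in $Q_R$ with $h=y-x\ge0$ and every lattice path $\pi$ from $u$ to $v$,
\[
\log|G_{Q_R}(u,v)|\ge-\gamma h+S(\pi)-(L+Ct)|\pi|-Ct\Big(1+\frac{th}{L^2}\Big).
\]
\end{proposition}

\begin{proof}
Let $\ell=\lfloor c_1L^2/t\rfloor$ with a small constant $c_1$. By \eqref{eq:range} we have $\ell\ge1$. Suppose first that $i=j$ and $h\le\ell$, and use the expansion of the previous proof with $\Lambda=Q_R$. If $c_0$ and $c_1$ are small, then Lemma \ref{lem:1d} and (A2) give $|G^{(0)}(u,v)|\ge e^{-\gamma h-L/8}$. For $r\ge1$, \eqref{eq:term} and \eqref{eq:Spi} give $|G^{(r)}(u,v)|\le e^{-\gamma h-rL/2}$. Thus $|G_{Q_R}(u,v)|\ge\frac12|G^{(0)}(u,v)|$, and by Lemma \ref{lem:1d},
\begin{align}\label{eq:short}
\log|G_{Q_R}(u,v)|\ge-\gamma h+S_j(y)-S_j(x)-Ct.
\end{align}

In general, cut $\pi$ into its $|\pi|$ transverse edges and at most $|\pi|+1+h/\ell$ horizontal pieces of length at most $\ell$. By the first part of (A3), $\log|G_{Q_R}(u,v)|$ is at least the sum of the corresponding quantities for the pieces, minus $t$ for each cut. Each transverse edge contributes at least $-L-t$ by the second part of (A3), and each horizontal piece is bounded by \eqref{eq:short}. Adding these bounds proves the claim.
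\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Outline of the proof}

The asymptotic formula follows from Theorem \ref{thm:coupling} and the next three propositions. From this section, the proof of Theorem \ref{thm:coupling} uses only Proposition \ref{prop:rough}.

\begin{proposition}\label{prop:rough}
For $0<s\le1/L$ and $N\ge0$,
\begin{align}\label{eq:rough}
\tau_s(N)\le\exp\big(-s\gamma N+CL^{1/2}+CNL^{-3/2}\log L\big).
\end{align}
Almost surely $G=\lim_RG_{Q_R}$ exists, does not depend on the center of the boxes, and has exponentially decaying columns. For $u,v\in Q_R$,
\begin{align}\label{eq:geom}
G(u,v)-G_{Q_R}(u,v)=\sum_{w\in Q_R,\ w'\notin Q_R,\ w\sim w'}G_{Q_R}(u,w)h_{ww'}G(w',v).
\end{align}
\end{proposition}

By Fatou's lemma, $G$ satisfies the conclusions of Lemma \ref{lem:triangle}, and $\ev|G(u,v)|^s\le\tau_s(\dist(u,v))$.

\begin{proposition}\label{prop:sharp}
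For $s=L^{-41/40}$,
\[
\limsup_{N\to\infty}\frac{\log\tau_s(N)}{sN}\le-\gamma+\frac{\kappa\sigma^2}L+CL^{-41/40}\log L.
\]
\end{proposition}

Let $X(m,n)=-\log|G((m,o),(n,o))|$.

\begin{proposition}\label{prop:limit}
The variables $X(0,N)/N$ converge in mean to a constant $\gamma_\Gamma(\eps)$. For every $n\ge1$,
\[
\ev X(0,n)^2\le Cn^2,\qquad\gamma_\Gamma(\eps)\le\frac{\ev X(0,n)+C}n.
\]
\end{proposition}

\begin{proof}[Proof of \eqref{eq:main}]
By Jensen's inequality, $-\ev X(0,N)\le s^{-1}\log\tau_s(N)$. Propositions \ref{prop:sharp} and \ref{prop:limit} therefore give
\[
\gamma_\Gamma(\eps)\ge\gamma-\frac{\kappa\sigma^2}L-CL^{-41/40}\log L.
\]
For the converse take $n=\lfloor L^{5/2}\rfloor$ in Theorem \ref{thm:coupling}, and let $Z=X(0,n)-\gamma n+D_L((0,o),(n,o))$. Outside an event of probability $e^{-c\log^2L}$ we have $|Z|\le CL^{9/8}\log^5L$. The last term of $Z$ has mean $La(\sigma^2n/L^2)$ by \eqref{eq:scaling}, and variance at most $\sigma^2n$ by Gaussian concentration. Hence $\ev Z^2\le Cn^2$, and the Cauchy--Schwarz inequality gives $|\ev Z|\le CL^{9/8}\log^5L$. By Lemma \ref{lem:BLPP}(c),
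\[
\ev X(0,n)\le\gamma n-\frac{\kappa\sigma^2n}L+CL^{5/4}\log L.
\]
Proposition \ref{prop:limit} now gives $\gamma_\Gamma(\eps)\le\gamma-\kappa\sigma^2/L+CL^{-5/4}\log L$. Both error terms are $O(L^{-1-1/50})$.
\end{proof}

The statements about transfer matrices are proved in Section \ref{subsec:strip}.

\subsection{Fractional moments on two scales}

When estimating $m_s(n)$ we may take $u=(0,o)$, because $o$ is arbitrary. By reflection we may take $w=(h,j)$ with $h\ge0$. Then $\Lambda\subset Q_n$, and either $h=n$ or $|j-o|=n$.

\begin{proof}[Proof of Proposition \ref{prop:rough}]
Jensen's inequality gives $\tau_s\le\tau_{1/L}^{sL}$, so it suffices to treat $s=1/L$. Take $R=n=\lfloor L^{3/2}\rfloor$ and $t=KL^{1/2}$. By \eqref{eq:goodprob} we can choose the constant $K$ so that $\pr(\cA^c)\le e^{-2\gamma n/L}$. Since $t+\sqrt{tn}+tn/L\le CL$, the bound \eqref{eq:up2} gives $\log|G_\Lambda(u,w)|\le-\gamma n+CL$ on $\cA$, in both cases for $w$. On $\cA^c$ we use the Cauchy--Schwarz inequality and Fact \ref{fact:AM}. The result is $m_s(n)\le Ce^{-\gamma n/L}$. By Lemma \ref{lem:iterate},
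\[
\tau_s(N)\le C\exp\Big(\Big\lfloor\frac N{n+2}\Big\rfloor\Big(C\log L-\frac{\gamma n}L\Big)\Big),
\]
which implies \eqref{eq:rough}.

In particular, $\tau_{1/L}(N)$ decays exponentially in $N$. The identity \eqref{eq:geom} holds with $G$ replaced by $G_\Lambda$ for any finite $\Lambda\supset Q_{R+1}$. By the Cauchy--Schwarz inequality, for fixed $u,v$ the quantity $\ev|G_\Lambda(u,v)-G_{Q_R}(u,v)|^{1/(2L)}$ is exponentially small in $R$, uniformly in such $\Lambda$. The Borel--Cantelli lemma gives the existence of $G$ and its independence of the center, and \eqref{eq:geom} follows by taking the limit. The decay of the columns follows from Fatou's lemma and the Borel--Cantelli lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Take $R=n=\lfloor L^{41/20}\rfloor$ and $t=L^{3/5}$. Then \eqref{eq:range} holds, and $\eta\le2L^{77/80}$ in \eqref{eq:eta}. By \eqref{eq:goodprob}, the complement of $\cA\cap\cC$ has probability at most $\exp(-cL^{3/5})$. Since $2s\le1/L$, Proposition \ref{prop:rough} and the Cauchy--Schwarz inequality give
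\[
\ev\big[|G_\Lambda(u,w)|^s;(\cA\cap\cC)^c\big]\le\exp\big(-s\gamma n+CL^{11/20}\log L-cL^{3/5}\big)\le e^{-s\gamma n}.
\]
Now work on $\cA\cap\cC$. If $|j-o|=n$, then \eqref{eq:up3} gives $|G_\Lambda(u,w)|\le e^{-\gamma n}$. If $h=n$, then \eqref{eq:up1} and \eqref{eq:round} give
\[
\log|G_\Lambda(u,w)|\le-\gamma n+D_b(u,w)+C\eta,\qquad b=L-C\eta\ge L/2.
\]
Use \eqref{eq:scaling} and Lemma \ref{lem:BLPP}(b) with $\theta=sb$ and $T=\sigma^2n/b^2$. As $s\eta\le1$, we obtain
\[
m_s(n)\le C\exp\Big(sn\Big(-\gamma+\frac{\kappa\sigma^2}b+\frac{s\sigma^2}2\Big)\Big).
\]
By Lemma \ref{lem:iterate},
\[
\limsup_{N\to\infty}\frac{\log\tau_s(N)}{sN}\le\frac{\log(Cn^Cm_s(n))}{s(n+2)}\le-\gamma+\frac{\kappa\sigma^2}L+C\Big(\frac\eta{L^2}+s+\frac{\log L}{sn}\Big).
\]
The three error terms are at most of order $L^{-83/80}$, $L^{-41/40}$ and $L^{-41/40}\log L$.
\end{proof}

\subsection{Existence of the decay rate}

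\begin{proof}[Proof of Proposition \ref{prop:limit}]
The array $X$ is stationary under horizontal shifts. By Lemma \ref{lem:triangle}(b), for $l<m<n$,
\begin{align}\label{eq:subadd}
X(l,n)\le X(l,m)+X(m,n)+\zeta_{l,m,n},\qquad\zeta_{l,m,n}\ge0,\quad\ev\zeta_{l,m,n}^2\le C_1^2.
\end{align}
By parts (a) and (c) of the same lemma, $X(m,m+1)$ and the negative part of $X(0,n)$ have second moments bounded by $C$. Iterating \eqref{eq:subadd} gives $\ev X(0,n)^2\le Cn^2$. The sequence $\ev X(0,n)+C_1$ is subadditive and bounded below. Hence $\ev X(0,n)/n$ converges to $\gamma_\Gamma(\eps):=\inf_n(\ev X(0,n)+C_1)/n$.

Fix $n$, and split $[0,N]$ into blocks of length $n$ and one block of length at most $n$. By \eqref{eq:subadd} and the ergodic theorem,
\[
\limsup_{N\to\infty}\ev\Big(\frac{X(0,N)}N-\frac{\ev X(0,n)}n\Big)^+\le\frac{C_1}n.
\]
Letting $n\to\infty$ shows that $\ev(X(0,N)/N-\gamma_\Gamma(\eps))^+\to0$. Since the expectations converge, so does $X(0,N)/N$ in mean.
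\end{proof}

\subsection{Lyapunov exponents of strips}\label{subsec:strip}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
Suppose that $\Gamma$ has $W$ vertices. The transfer matrices of $H$ are symplectic, so their Lyapunov exponents are $\pm\gamma_1,\dots,\pm\gamma_W$ with $\gamma_1\ge\dots\ge\gamma_W\ge0$. The $W$ functions $G(\cdot,(0,j))$ solve $H\psi=E\psi$ on $\{x\ge1\}$ and decay exponentially.

Their values on $\{0\}\times\Gamma$ are almost surely linearly independent. Indeed, the inverse of the block of $G_{Q_R}$ on $\{0\}\times\Gamma$ is a Schur complement, whose entries are tight in $R$ by Fact \ref{fact:AM}. The limiting block is therefore invertible. By Oseledets' theorem, $\gamma_W>0$ and these functions span the stable subspace. Consequently, almost surely,
\[
\frac1n\log\max_{i,j}\big(|G((n,i),(0,j))|+|G((n+1,i),(0,j))|\big)\to-\gamma_W.
\]
By Lemma \ref{lem:triangle}(b) and (c), for fixed $\eps$ the variables $\log|G((n,i),(0,j))|+X(0,n)$ are tight in $n$. Hence $\gamma_W=\gamma_\Gamma(\eps)$.

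Now let $W=2$. Lemma \ref{lem:BLPP}(d) and \eqref{eq:main} give the formula for $\gamma_2$. The Thouless formula for strips \cite{CS} states that
\[
\tfrac12(\gamma_1+\gamma_2)=\int\log|E-E'|\,d\mathcal N_\eps(E'),
\]
where $\mathcal N_\eps$ is the integrated density of states. For $\eps=0$ the integral equals $\gamma$. The measures $d\mathcal N_\eps$ are supported in a fixed interval, and have uniformly bounded densities by the Wegner estimate \cite{AW}. The coupling has norm $\eps$, so $\sup|\mathcal N_\eps-\mathcal N_0|\le C\eps$. Split the integral at $|E-E'|=\eps$ and integrate the outer part by parts. This gives $\gamma_1+\gamma_2=2\gamma+O(\eps L)$, and the formula for $\gamma_1$ follows.
\end{proof}

\section{Proofs of Theorems \ref{thm:coupling} and \ref{thm:TW}}\label{sec:fluct}

\begin{proof}[Proof of Theorem \ref{thm:coupling}]
Take $R=\lceil L^5\rceil$ and $t=\log^2L$. Then \eqref{eq:range} holds and $t\le\eta\le2n^{1/4}t=o(L)$. We work on the intersection of $\cA\cap\cC$ with the following two events.
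\begin{itemize}
\item $|G(z,z')|\le e^t$ for all $z,z'\in Q_{R+1}$.
\item $|B(\pi)|\le C\sqrt{tn(|\pi|+1)}$ for all paths whose endpoints are sites of $Q_R$ with times in $[0,n]$.
\end{itemize}
By \eqref{eq:goodprob}, Lemma \ref{lem:triangle}(a) and Lemma \ref{lem:BLPP}(a), the intersection has probability at least $1-e^{-c\log^2L}$. Let $u,v$ be as in the theorem, and put $h=y-x$.

We first pass to finite volume. By \eqref{eq:geom} and \eqref{eq:up3}, $|G(u,v)-G_{Q_R}(u,v)|\le e^{-cL^5}$. Proposition \ref{prop:lower}, applied to a path with $|i-j|\le2L^3$ jumps, and \eqref{eq:Spi} give $|G_{Q_R}(u,v)|\ge e^{-CL^4}$. Thus $\log|G(u,v)|$ and $\log|G_{Q_R}(u,v)|$ differ by at most $1$.

Next let $b\in[L/2,L]$, and let $\pi$ be a maximizer for $D_b(u,v)$. Comparing it to a path with $|i-j|$ jumps, we get
\[
\tfrac12L\big(|\pi|-|i-j|\big)\le C\sqrt{tn(|\pi|+1)}\le\tfrac14L(|\pi|+1)+Ctn/L.
\]
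Therefore
\[
|\pi|\le r_*:=1+2|i-j|+Ctn/L^2\le CL^3.
\]
In particular, $\pi$ only uses chains meeting $Q_R$.

By \eqref{eq:up1} and \eqref{eq:round}, and by the bound on the number of jumps for $b=L-C\eta$,
\[
\log|G(u,v)|+\gamma h\le D_{L-C\eta}(u,v)+C\eta\le D_L(u,v)+C\eta r_*.
\]
Now let $\pi$ be a maximizer for $D_L(u,v)$. Proposition \ref{prop:lower} for $\lfloor\pi\rfloor$ and \eqref{eq:round} give
\[
\log|G(u,v)|+\gamma h\ge D_L(u,v)-C\eta r_*-Ct^2n/L^2.
\]
Both errors are at most $Cn^{1/4}t^2(1+|i-j|+n/L^2)$. Since $Ct^2\le\log^5L$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:TW}]
Let $u=(0,1)$ and $v=(n,k)$, and work on the event of the previous proof. By the reflection principle we may also assume that $|B_j(x)|\le\sqrt{tn}\le L/\sqrt{\log L}$ for all $x\in[0,n]$ and all chains meeting $Q_R$.

We claim that a maximizer $\pi$ for $D_L(u,v)$ has exactly $k-1$ jumps. Suppose that $|\pi|=k-1+2p$ with $p\ge1$. Replace its walk $(j_l)$ by $\hat\jmath_l=\min(k,\max_{m\le l}j_m)$, and merge consecutive segments on the same chain. The new path has $k-1$ jumps. We have $\hat\jmath_l=j_l$ at the first visit to each of $1,\dots,k$, so at most $2p$ segments have moved. The value of $\sigma B(\pi)-L|\pi|$ has thus increased by at least $2pL-8p\sigma\sqrt{tn}>0$, a contradiction.

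It follows that $D_L(u,v)=\sigma M-(k-1)L$, where $M$ is the maximum of $B(\pi)$ over paths from $u$ to $v$ with $k-1$ jumps. By \cite{Bar,GTW}, $M/\sqrt n$ has the law of $\lambda_k$. By Theorem \ref{thm:coupling}, with probability tending to one,
\[
k^{1/6}\big|Y_\eps-M/\sqrt n\big|\le Ck^{7/6}n^{-1/4}\log^5L\le C(\log L)^{-5/6}.
\]
This proves the first claim. The second follows because $k^{1/6}(\lambda_k-2\sqrt k)$ converges to the GUE Tracy--Widom law \cite{TW}.
\end{proof}

\section{Appendix}

\subsection{The Brownian embedding}

\begin{proof}[Proof of Lemma \ref{lem:embed}]
We drop the index $j$. The direction $z_x$ of $\Phi(x)$ is a Markov chain on the projective line, driven by the transfer matrices $T_x$. Let $P$ be its transition operator. The matrices $T_x$ are bounded and generate a non-compact, strongly irreducible subgroup of $SL_2(\R)$. By Le Page's theorem (\cite{BL}, Part A, Chapter V) the chain has a unique stationary law $\nu$, and for some $\alpha\in(0,1)$ and every $f\in C^\alpha$, $P^mf\to\nu(f)$ exponentially fast in $C^\alpha$. Hence the equation $F-PF=f-\nu(f)$ has a solution $F\in C^\alpha$.

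We use Gordin's martingale decomposition. Let $U_x=\log(\|\Phi(x+1)\|/\|\Phi(x)\|)$ and $f(z)=\ev[U_x\mid z_x=z]$. The function $f$ is Lipschitz, and $\nu(f)=\gamma$ by Furstenberg's formula. The variables
\[
\xi_x=\gamma-U_x-F(z_{x+1})+F(z_x)
\]
are bounded martingale differences, and $S(y)-S(x)=\sum_{x\le m<y}\xi_m+O(1)$. Azuma's inequality gives (a).

The conditional variance $v(z)=\ev[\xi_x^2\mid z_x=z]$ belongs to $C^\alpha$. By the same decomposition, $\sum_{0\le x<m}(v(z_x)-\nu(v))$ is a martingale with bounded increments plus a bounded term. The martingale central limit theorem and Theorem \ref{thm:one} then show that $\nu(v)=\sigma^2$.

Sample the potential at negative $x$, and let $\widetilde B$ be an independent standard Brownian motion. Set $\rho_0=0$ and proceed recursively. Given the past, use Skorokhod's randomized two-point embedding to find a stopping time $\rho_{x+1}\ge\rho_x$ such that $\widetilde B(\rho_{x+1})-\widetilde B(\rho_x)$ has the conditional law of $\xi_x$ given $z_x$. Declare this increment to be $\xi_x$, and sample the potential at $x$ from its conditional law given $z_x$ and $\xi_x$. The resulting potential is i.i.d.\ with the correct law, and $S(m)-S(0)=\widetilde B(\rho_m)+O(1)$.

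The increment $\rho_{x+1}-\rho_x$ has conditional mean $v(z_x)$. It is dominated by the exit time of a Brownian motion from a fixed interval, so it has a uniformly bounded conditional exponential moment. The maximal forms of the Bernstein and Azuma inequalities give
\[
\pr\Big(\max_{m\le n}|\rho_m-\sigma^2m|>\delta\Big)\le Ce^{-t},\qquad\delta=C(\sqrt{nt}+t)\ge\sigma^2.
\]
For each $m\le n$, the oscillation of $\widetilde B$ within distance $\delta$ of $\sigma^2m$ exceeds $C\sqrt{\delta t}$ with probability at most $Ce^{-t}$. Since $\sqrt{\delta t}\le C(n^{1/4}t^{3/4}+t)$, part (b) holds with $B(x)=\widetilde B(\sigma^2x)/\sigma$.
\end{proof}

\subsection{Estimates for the last passage problem}

Bounds of the type in part (a) of Lemma \ref{lem:BLPP} are standard for the parabolic Anderson model, see \cite{CKM,CMS}.

\begin{proof}[Proof of Lemma \ref{lem:BLPP}]
(a) Consider the paths with at most $r\ge1$ jumps. For an integer $m\ge1$, round the jump times down to multiples of $T/(mr)$. This changes $B(\pi)$ by a variable of variance at most $2T/m$, and there are at most $(Cm)^r$ rounded paths. Dudley's entropy bound gives $\ev\sup_{|\pi|\le r}B(\pi)\le C\sqrt{Tr}$. Each $B(\pi)$ has variance $T$. By Gaussian concentration, for every $r\ge0$,
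\[
\pr\Big(\sup_{|\pi|\le r}|B(\pi)|>C\sqrt{tT(r+1)}\Big)\le2e^{-t(r+1)}.
\]
Summing over $r$ proves (a). It follows that the suprema defining $D$ and $D_b$ may be restricted to a bounded number of jumps, so they are attained by compactness. Using $|\pi|\ge|i-j|$ and integrating over $t$, we also get
\begin{align}\label{eq:crude}
\ev D((0,i),(T,j))\le1+CT-\tfrac12|i-j|.
\end{align}

(b) The function $a_i(T)=\ev D((0,i),(T,i))$ is non-negative and superadditive. Hence $a_i(T)/T$ converges to its supremum, which is finite by \eqref{eq:crude}. The limit does not depend on $i$, because $|a_i-a_j|\le2|i-j|$. By time reversal, $D((T,j),(2T,i))$ has the law of $D((0,i),(T,j))$. Concatenating paths gives
\begin{align}\label{eq:reflect}
2\,\ev D((0,i),(T,j))\le a_i(2T)\le2\kappa T.
\end{align}
Gaussian concentration gives $\ev e^{\theta(D-\ev D)}\le e^{\theta^2T/2}$ for $D=D((0,i),(T,j))$, and (b) follows.

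(c) The upper bound was just proved. Let $T\ge1$ and $\theta=T^{-1/2}$. We have $a_i\le a+C$ for all $i$, since $\Gamma$ is finite or transitive. Use Gaussian concentration with \eqref{eq:reflect} when $|i-j|$ is at most a large multiple of $T$, and with \eqref{eq:crude} otherwise. This gives
\[
\sup_i\sum_j\ev e^{\theta D((0,i),(T,j))}\le CT^Ce^{\theta a(2T)/2}.
\]
Split a path of duration $mT$ at the multiples of $T$, and sum over its positions at these times. By independence and Jensen's inequality,
\[
e^{\theta a(mT)}\le\big(CT^Ce^{\theta a(2T)/2}\big)^m.
\]
Letting $m\to\infty$ yields $\kappa T\le a(2T)/2+C\sqrt T\log(2T)$, which is the lower bound.

(d) Let $\Gamma=\{1,2\}$ and $F_j(T)=D((0,1),(T,j))$. These functions are continuous, since on a compact time interval only a bounded number of jumps is needed. Decomposing a path at its last jump gives
\[
K_j(T):=F_j(T)-B_j(T)=\max\Big(F_j(0),\ \sup_{x\le T}\big(F_{3-j}(x)-1-B_j(x)\big)\Big).
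\]
Thus $Z=F_1-F_2$ stays in $[-1,1]$. The processes $K_1,K_2$ are non-decreasing, $K_1$ increases only when $Z=-1$, and $K_2$ increases only when $Z=1$. By It\^o's formula,
\[
d(Z^2)=2Z\,d(B_1-B_2)+2\,dT-2\,dK_1-2\,dK_2.
\]
Taking expectations gives $\ev K_1(T)+\ev K_2(T)=T+O(1)$. Since $|\ev K_1-\ev K_2|=|\ev Z|\le1$, we get $\ev F_1(T)=T/2+O(1)$, so $\kappa=\frac12$. A general $\Gamma$ contains an edge at $o$, and restricting the paths to that edge shows that $\kappa\ge\frac12$.
\end{proof}

\end{document}
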